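\documentclass[10pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\def\eproof{\rule{3mm}{3mm}\newline}
\def\Hn{{\bf H}^n}
\def\Vol{\mathrm{Vol}}
\def\size{\mathrm{size}}
\def\Ad{\mathrm{Ad}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cF{{\mathcal F}}
\def\cH{{\mathcal H}}
\def\cS{{\mathcal S}}
\def\hh{{\mathfrak h}}
\def\mm{{\mathfrak m}}

\title{Short orthogeodesics and the least volume of hyperbolic n-manifolds with geodesic boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
In this paper we determine, up to a logarithmic factor, the least volume of a compact hyperbolic $n$-manifold with totally geodesic boundary that has an orthogeodesic of length at most $l$. For every $n\geq 3$ it is $l^{2-n}$, the size of a single term of the Bridgeman--Kahn identity. Doubling gives closed hyperbolic $n$-manifolds of volume at most $V$ and systole at most $V^{-1/(n-2)+o(1)}$. The manifolds are made by gluing arithmetic pieces along hypersurfaces that need not be totally geodesic. The same gluing shows that, in every dimension, each convex cocompact free Kleinian group has arbitrarily small deformations that lie in uniform lattices.
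\end{abstract}

\section{Introduction}

Consider a compact hyperbolic $n$-manifold $M$, with $n\geq 3$, whose boundary is totally geodesic and non-empty. A geodesic arc that meets $\partial M$ at right angles at both ends is called an {\em orthogeodesic}. Bridgeman and Kahn \cite{BK} proved that $\Vol(M)$ is the sum of $F_n(l)$ over the lengths $l$ of the orthogeodesics, for a positive function $F_n$ that grows like $l^{2-n}$ as $l\to 0$. A short orthogeodesic therefore costs volume, and one would like to know how much. Define $V_n(l)$ to be the infimum of $\Vol(M)$ over all such $M$ that have an orthogeodesic of length at most $l$.

\begin{theorem}\label{main}
For each $n\geq 3$ there are constants $c_n,C_n>0$ such that for $0<l\leq \frac12$
$$\frac{c_n}{l^{n-2}}\ \leq\ V_n(l)\ \leq\ \frac{C_n}{l^{n-2}}\left(\log\frac1l\right)^{n-1}.$$
\end{theorem}

The lower bound is that of \cite{BK}, and the upper bound is what we prove. Arbitrarily short orthogeodesics were constructed by Agol \cite{Ag} for $n=4$, and by Belolipetsky and Thomson \cite{BT} and Bergeron, Haglund and Wise \cite{BHW} in all dimensions. In \cite{BT} the volume is bounded by some power of $1/l$, but the exponent was not determined. Doubling gives the corresponding statement for systoles.

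\begin{theorem}\label{closed}
For $n\geq 3$ and $0<l\leq\frac12$ there is a closed hyperbolic $n$-manifold with a closed geodesic of length at most $l$ and with volume at most $C_n\, l^{2-n}(\log\frac1l)^{n-1}$. The geodesic crosses a closed embedded totally geodesic hypersurface, and among manifolds with such a geodesic the exponent $n-2$ cannot be lowered.
\end{theorem}

The earlier constructions, like that of Gromov and Piatetski-Shapiro \cite{GPS}, glue arithmetic manifolds along totally geodesic hypersurfaces. We show that any slab in $\Hn$, however thin and wherever placed, can be spanned by a lift of a closed hypersurface of controlled size in a cover of a given arithmetic manifold. Across this hypersurface one can pass from the lattice to a commensurable one. The resulting flexibility also extends to all dimensions, for free groups, the theorem of Brooks \cite{Br} that convex cocompact Kleinian groups in dimension three can be perturbed into uniform lattices.

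\begin{theorem}\label{free}
Let $k\neq{\bf Q}$ be a totally real number field and let $q$ be a quadratic form over $k$ of signature $(n,1)$ whose other conjugates are positive definite. Then every convex cocompact free group $F<O(q,k)$ is contained in a torsion-free uniform lattice of $\mathrm{Isom}(\Hn)$.

Consequently every convex cocompact free subgroup of $\mathrm{Isom}(\Hn)$ has arbitrarily small deformations that are contained in uniform lattices, and its quotient is a geometric limit of closed hyperbolic $n$-manifolds.
\end{theorem}

\section{Finite covers of arithmetic manifolds}
In this section we fix an arithmetic lattice and recall how its convex cocompact subgroups are completed to subgroups of finite index. A {\em plane} is a totally geodesic hypersurface of $\Hn$, and $N_r(X)$ is the open $r$-neighborhood of $X$. The letter $C$ stands for constants that depend only on $n$ and on choices made once and for all.

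Fix $k$ and $q$ as in Theorem \ref{free}, and let $G$ be the group of isometries of $\Hn$ that lie in $O(q,k)$. Let $\Gamma$ be a torsion-free subgroup of finite index in the integral points of $G$. Then $\Gamma$ is a uniform lattice, and $G$ is dense in $\mathrm{Isom}(\Hn)$ and commensurates $\Gamma$. The planes orthogonal to vectors of $k^{n+1}$ are called {\em rational}. They are dense, and each has a cocompact stabilizer in $\Gamma$. We fix one rational plane $P$, and write $\Delta$ for the group of elements of $\Gamma$ that preserve $P$ and each of its sides.

By compactness there is a finite union $\cH$ of $\Gamma$-orbits of rational planes such that every geodesic segment of length $1$ is crossed, at an interior point and at an angle greater than $\pi/4$, by a plane of $\cH$. This family is locally finite. Its complementary components, the {\em chambers}, have diameter at most $1$. Let $\cC$ be the CAT(0) cube complex dual to $\cH$. Each chamber is a vertex of $\cC$, the hyperplanes of $\cC$ correspond to the planes of $\cH$, and two hyperplanes cross exactly when their planes do.

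\begin{theorem}{(Bergeron--Haglund--Wise \cite{BHW}; see also \cite{BW,HW,Ag2})}
The group $\Gamma$ acts properly and cocompactly on $\cC$. After replacing $\Gamma$ by a subgroup of finite index, there are a finitely generated right-angled Coxeter group $W$ containing $\Gamma$ and a $\Gamma$-equivariant embedding of $\cC$ as a convex subcomplex of the Davis complex $\cD$ of $W$.
\end{theorem}

We make this replacement. Here $W$ acts simply transitively on the vertices of $\cD$, and each hyperplane of $\cD$ is the mirror of a reflection. We identify convex subcomplexes with their vertex sets. A hyperplane {\em borders} a convex set $Y$ if it is dual to an edge with exactly one endpoint in $Y$. Its {\em far side} is the side not containing $Y$. We use the following standard facts, for which see \cite{Ha}.

\begin{enumerate}
\item[(C1)] A vertex outside $Y$ is on the far side of a hyperplane bordering $Y$. More generally, a convex set disjoint from $Y$ is separated from it by such a hyperplane. Two distinct hyperplanes bordering $Y$ either cross or have disjoint far sides.
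\item[(C2)] Let $\cF$ be the set of hyperplanes bordering $Y$, and for $J\subseteq\cF$ let $W_J$ be generated by the reflections in the members of $J$. Then $W_\cF$ is the right-angled Coxeter group on $\cF$ in which two generators commute when their hyperplanes cross. The sets $wY$, $w\in W_\cF$, partition the vertices of $\cD$, and no $W_\cF$-translate of a member of $\cF$ crosses $Y$.
\item[(C3)] The set $W_JY$ is convex. The hyperplanes bordering it are the $W_J$-translates of the members of $\cF\setminus J$.
\end{enumerate}

For $H<\Gamma$ and an $H$-invariant set $X\subseteq\Hn$ we put $\size(X/H)=\Vol(N_1(X)/H)$. The injectivity radius of $\Hn/H$ is at least that of $\Hn/\Gamma$, so a maximal $1$-separated net in $X/H$ shows that
\begin{equation}\label{nbd}
\Vol(N_r(X)/H)\leq C(r)\,\size(X/H).
\end{equation}
For a non-empty open convex set $Z$ let $Y(Z)\subseteq\cC$ be the convex hull of the chambers that meet $Z$.

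\begin{lemma}\label{hull}
If $Z$ is invariant under $H<\Gamma$, then $Y(Z)$ has at most $C\,\size(Z/H)$ orbits of vertices under $H$.
\end{lemma}

{\bf Proof:} Let $p$ be a point at distance $d$ from $Z$, and let $z$ be the nearest point of $\overline Z$. Take a plane that crosses $[z,p]$ at an angle greater than $\pi/4$ and at distance at least $1$ from $z$. The angle of parallelism at distance $1$ is less than $\pi/4$, so this plane misses the plane through $z$ orthogonal to $[z,p]$. It therefore separates $p$ from $Z$. Hence at least $d-2$ planes of $\cH$ separate $p$ from $Z$.

Choose $a$ so that every vertex of $\cC$ is within $a$ edges of a chamber. If a chamber is within $a$ edges of $Y(Z)$, at most $a$ planes separate it from $Z$, so it lies in $N_{a+4}(Z)$. The volumes of the chambers are bounded below and $\cC$ is uniformly locally finite. Now apply (\ref{nbd}).
\eproof

The next lemma is Scott's reflection argument \cite{Sc} in the form given in \cite{Ha,BHW}. For linear bounds of this kind see also \cite{HP}.

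\begin{lemma}\label{cover}
Let $Z$ be a non-empty open convex set, invariant under $H<\Gamma$, with $\size(Z/H)$ finite. Then $H$ lies in a subgroup $\Gamma'<\Gamma$ of index at most $C\,\size(Z/H)$ such that $\gamma Z\cap Z=\emptyset$ for all $\gamma\in\Gamma'\setminus H$.
\end{lemma}

{\bf Proof:} Let $\cF$ be the set of hyperplanes of $\cD$ bordering $Y=Y(Z)$. The group $H$ normalizes $W_\cF$, and by (C2) the index of $W_\cF H$ in $W$ is at most the number of $H$-orbits in $Y$. Put $\Gamma'=\Gamma\cap W_\cF H$. If $\gamma=wh\in\Gamma'$ and $\gamma Z$ meets $Z$, then some chamber meets both sets. Thus $wY$ meets $Y$, and $w=1$.
\eproof

\section{Plugs}
A {\em slab} is an ordered pair $(E^-,E^+)$ of disjoint non-empty closed subsets of $\Hn$. We write $E=E^-\cup E^+$. Let $Z$ be a non-empty bounded open convex set. A {\em plug} for $(E^-,E^+,Z)$ is a triple $(H,f,K)$. Here $H$ is a subgroup of $\Gamma$, the set $K\supseteq Z$ is convex and $H$-invariant with $K/H$ relatively compact, and $f$ is a smooth $H$-invariant function on $\Hn$ with $0$ as a regular value. We require that
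\begin{enumerate}
\item[(a)] $h(E\cup Z)$ is disjoint from $E\cup Z$ for every $h\in H\setminus\{1\}$;
\item[(b)] $f<0$ on $E^-$, $f>0$ on $E^+$, and $f^{-1}(0)\subseteq K$.
\end{enumerate}
The {\em size} of the plug is $\size(K/H)$. We put $\tilde S=f^{-1}(0)$ and call $S=\tilde S/H$ the {\em wall}. It is a closed two-sided hypersurface in $\Hn/H$, possibly disconnected. The {\em reversed} plug $(H,-f,K)$ is a plug for $(E^+,E^-,Z)$.

\begin{lemma}\label{plug}
Suppose that
\begin{enumerate}
\item[$(*)$] whenever $B^-$ and $B^+$ are closed half-spaces disjoint from $Z$, with $B^-$ meeting $E^-$ and $B^+$ meeting $E^+$, they are disjoint from each other.
\end{enumerate}
Then for every subgroup $\Gamma'<\Gamma$ of finite index there is a plug for $(E^-,E^+,Z)$ with $H<\Gamma'$ and size at most $C\,[\Gamma:\Gamma']\,\Vol(N_1(Z))$.
\end{lemma}

{\bf Proof:} Let $Y=Y(Z)$, which is finite, and let $\cF$ be the set of hyperplanes of $\cD$ bordering it. Call a hyperplane of $\cD$ {\em real} if it crosses $\cC$, so that it corresponds to a plane of $\cH$. If $\mm$ is real and does not cross $Y$, write $B(\mm)$ for the closed half-space of $\Hn$ on the side away from $Y$. It is disjoint from $Z$.

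Let $\cF^\pm$ consist of the real $\hh\in\cF$ for which $B(\hh)$ meets $E^\pm$. By $(*)$, a member of $\cF^+$ and a member of $\cF^-$ are distinct and their planes do not cross. As $\cC$ is convex, they do not cross in $\cD$ either. We define
$$J=\cF\setminus(\cF^+\cup\cF^-),\qquad H=\Gamma'\cap W_J.$$
For a real $\hh\in J$ the half-space $B(\hh)$ is disjoint from $E\cup Z$. Let $U^\pm$ be the union of the half-spaces $B(\mm)$ over all real $\mm\in W_J\cF^\pm$. These sets are closed and $H$-invariant. We put $K=\Hn\setminus(U^+\cup U^-)$, a convex set containing $Z$.

{\em The size of $K$.} By (C1) and (C3), each chamber that meets $K$ is a vertex of $\cC\cap W_JY$. Suppose that $wy$ and $w'y$ are such vertices, with $w,w'\in W_J$ and the same $y\in Y$, and that $\gamma wy=w'y$ for some $\gamma\in\Gamma'$. Then $\gamma=w'w^{-1}\in H$. So the number of $H$-orbits of these chambers is at most $\#Y$ times the number of $\Gamma'$-orbits of vertices of $\cC$. The bound on the size follows from Lemma \ref{hull}.

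{\em The sets $U^+$ and $U^-$ are disjoint.} Let $\hh^\pm\in\cF^\pm$. Killing all the other generators maps $W_\cF$ onto the infinite dihedral group generated by the reflections in $\hh^+$ and $\hh^-$. In that group a conjugate of the first generator never commutes with a conjugate of the second. Hence a $W_J$-translate of $\hh^+$ neither equals nor crosses a $W_J$-translate of $\hh^-$. Both border $W_JY$, so their far sides are disjoint by (C1).

{\em Claim. If $\mm\in W_J\cF$ is real, then either $\mm\in\cF$, or $B(\mm)\subseteq B(\hh)$ for some real $\hh\in J$.} Suppose that $\mm\notin\cF$. Then $\mm$ neither crosses nor borders $Y$, so by (C1) some $\hh\in\cF$ separates $Y$ from the carrier of $\mm$. The carrier contains a vertex of $W_JY$ and a vertex of $\cC$. Therefore $\hh$ crosses both $W_JY$ and $\cC$, which means that it lies in $J$ and is real. The far side of $\mm$ is contained in the far side of $\hh$, and the claim follows.

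{\em Property (a).} Let $h\in H\setminus\{1\}$. The convex sets $Y$ and $hY$ are disjoint, so they are separated by a hyperplane $\mm=h\hh'$ with $\hh'\in\cF$. This hyperplane crosses $\cC$ and $W_JY$, and $h$ preserves both. Hence $\hh'$ is a real member of $J$, and $E\cup Z$ lies on the same side of $\hh'$ as $Y$. Applying $h$ gives $h(E\cup Z)\subseteq B(\mm)$. If $\mm\in\cF$ then $\mm\in J$, because it crosses $W_JY$. In either case of the claim, then, $B(\mm)$ is contained in the half-space of a real member of $J$, and so it misses $E\cup Z$.

{\em Property (b).} A real $\mm\in W_J\cF^-$ that lies in $\cF$ borders $W_JY$ and is not in $\cF^+$, so it lies in $\cF^-$. By the claim, $U^-$ is therefore covered by the half-spaces of the real members of $\cF^-\cup J$. These miss $E^+$. In the same way $U^+$ misses $E^-$. Together with (a) this shows that
$$A^+=U^+\cup HE^+\quad\mbox{and}\quad A^-=U^-\cup HE^-$$
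are disjoint. A point of $E^\pm\setminus U^\pm$ lies in no $B(\hh)$ with $\hh\in\cF$, so it is in the closure of a chamber of $Y$. Thus $E^\pm\setminus U^\pm$ is bounded, and $A^\pm$ is closed. Choose a smooth $H$-invariant function equal to $\pm1$ on $A^\pm$, and obtain $f$ by subtracting a regular value in $(-1,1)$.
\eproof

\subsection{Slabs bounded by planes}
Let $\alpha$ be a geodesic line parametrized by arc length, and let $\alpha(t(x))$ be the point of $\alpha$ nearest to $x$. The level sets $\Pi(s)=\{t=s\}$ are the planes orthogonal to $\alpha$. Fix $0<\epsilon\leq\frac12$ and put
$$E^-(s)=\{t\leq s-\epsilon\},\qquad E^+(s)=\{t\geq s+\epsilon\}.$$
As in \cite{Ba}, orthogonal projection to $\Pi(s)$ maps both half-spaces into the closed disk $D(s)\subset\Pi(s)$ with center $\alpha(s)$ and radius $\rho$, where $\cosh\rho=\coth\epsilon$. We let $Z(s)=N_2(D(s))$. The disk has dimension $n-1$, so for $n\geq 3$
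\begin{equation}\label{disk}
\Vol(N_1(Z(s)))\leq Ce^{(n-2)\rho}\leq C\epsilon^{2-n}.
\end{equation}

\begin{lemma}\label{planar}
With this notation the following hold.
\begin{enumerate}
\item Every geodesic segment from $E^-(s)$ to $E^+(s)$ meets $D(s)$, and $D(s\pm2\epsilon)\subseteq Z(s)$.
\item For every $\Gamma'<\Gamma$ of finite index, $(E^-(s),E^+(s),Z(s))$ has a plug with $H<\Gamma'$ and size at most $C\,[\Gamma:\Gamma']\,\epsilon^{2-n}$.
\item If $\Pi(s)=P$, it also has a plug with $\tilde S=P$ and size at most $C\epsilon^{2-n}$.
\end{enumerate}
\end{lemma}

{\bf Proof:}
\begin{enumerate}
\item The projection takes segments to segments and fixes $\Pi(s)$, which gives the first statement. A point of $D(s\pm2\epsilon)$ projects into $D(s)$, and its distance $d$ from $\Pi(s)$ satisfies
$$\sinh d\leq\sinh(2\epsilon)\cosh\rho=2\cosh^2\epsilon<\sinh 2.$$
\item We check $(*)$. Let $B$ be a half-space containing a point $y\in E^+(s)$ and a point $x\in\Pi(s)$, and let $y'\in D(s)$ be the projection of $y$. In a hyperbolic right triangle the hypotenuse passes within distance $1$ of the opposite vertex. So $[x,y]$ passes within $1$ of $y'$, and $B$ meets $Z(s)$. A half-space that misses $Z(s)$ and meets $E^+(s)$ therefore lies in $\{t>s\}$. Likewise one that misses $Z(s)$ and meets $E^-(s)$ lies in $\{t<s\}$. Now use Lemma \ref{plug} and (\ref{disk}).
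\item Apply Lemma \ref{cover} to $Z(s)$ and the trivial group, and let $H=\Delta\cap\Gamma'$. Its index in $\Delta$ is at most $C\epsilon^{2-n}$. Projection to $P$ commutes with $H$ and maps $E\cup Z(s)$ into $Z(s)$, so (a) holds. Take $K=N_2(P)$ and let $f$ be the signed distance to $P$.
\end{enumerate}
\eproof

\section{Gluing along walls}
A {\em star} is a finite list of at least two plugs $(H_j,f_j,K_j)$, for data $(E_j^-,E_j^+,Z_j)$, with two properties. The sets $O_j=\Hn\setminus E_j^-$ are pairwise disjoint, and every geodesic segment that joins two different sets $O_j$ meets $D=\bigcap_j Z_j$. The following lemma is a Klein combination with a volume estimate.

\begin{lemma}\label{star}
Given a star, let $R\subseteq\bigcap_j(E_j^-\cup Z_j)$ lie within distance $r$ of $\bigcup_j\tilde S_j$. Then there is a subgroup $\Gamma'<\Gamma$ of finite index, containing every $H_j$, such that $N=\Hn/\Gamma'$ has the following properties.
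\begin{enumerate}
\item The walls $S_j$ embed in $N$ with disjoint images.
\item The set $R$ embeds in $N$, and a point of $R$ maps into $S_j$ only if it lies on $\tilde S_j$.
\item $\Vol(N)\leq C(r)\sum_j\size(K_j/H_j)$.
\end{enumerate}
\end{lemma}

{\bf Proof:} Let $H$ be the group generated by the $H_j$, and put $\hat E_j=E_j^-\cup Z_j$. For $h\in H_j\setminus\{1\}$, property (a) gives $h\hat E_j\subseteq O_j$. Also $O_j\subseteq E_i^-$ for $i\neq j$. Consider a reduced word $g=h_1\cdots h_p$, where $p\geq1$, $h_a\in H_{j_a}\setminus\{1\}$ and $j_a\neq j_{a+1}$. By induction on $p$,
\begin{equation}\label{ping}
gE^-_{j_p}\subseteq h_1E^-_{j_1}\qquad\mbox{and}\qquad g\hat E_{j_p}\subseteq h_1\hat E_{j_1}\subseteq O_{j_1}.
\end{equation}
Since $R\subseteq\hat E_j$ for all $j$, property (a) shows that $gR$ is disjoint from $R$. If $j\neq j_p$ then $\tilde S_j\subseteq O_j\subseteq E^-_{j_p}$, so $g\tilde S_j\subseteq h_1E^-_{j_1}$. This last set misses $R$ by (a). It misses $\tilde S_{j_1}$ because $f_{j_1}<0$ on it. It misses the other $\tilde S_i$ because it lies in $O_{j_1}$. Hence (1) and (2) hold with $\Hn/H$ in place of $N$.

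Let $A$ be the union of all $H$-translates of the $\tilde S_j$. We show that every segment $[x,y]$ with endpoints in $A$ lies in $\bigcup_jHK_j$. After translating we may assume that $x\in\tilde S_{j_0}$ and $y\in h_1\cdots h_p\tilde S_{j_{p+1}}$, where $p\geq0$ and consecutive indices among $j_0,\ldots,j_{p+1}$ are distinct. The only exception is when $x$ and $y$ lie on the same $\tilde S_j$, and then $[x,y]\subseteq K_j$. Put $g_a=h_1\cdots h_a$ and $g_0=1$. By (\ref{ping}), for $0\leq a\leq p$,
$$g_a^{-1}x\in O_{j_a}\qquad\mbox{and}\qquad g_a^{-1}y\in O_{j_{a+1}}.$$
So $[x,y]$ contains a point $z_a\in g_aD$. Now $D\subseteq K_j$ for all $j$. Thus $x$ and $z_0$ lie in $K_{j_0}$, the points $z_{a-1}$ and $z_a$ lie in $g_{a-1}K_{j_a}$, and $z_p$ and $y$ lie in $g_pK_{j_{p+1}}$. These sets are convex, and the segments between consecutive points cover $[x,y]$.

Every point of the convex hull of $A$ lies in a simplex with at most $n+1$ vertices in $A$, and a hyperbolic simplex is within a bounded distance of its edges. Let $Z$ be the $(r+1)$-neighborhood of the hull. By (\ref{nbd}),
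$$\size(Z/H)\leq C(r)\sum_j\size(K_j/H_j).$$
Lemma \ref{cover} embeds $Z/H$ in a cover $N$ satisfying (3). As $Z$ contains $R$ and $A$, properties (1) and (2) persist in $N$.
\eproof

All of the above applies, with the same constants, to any conjugate of $\Gamma$. Suppose that we have finitely many stars, each in a conjugate of $\Gamma$ by an element of $G$, and form the disjoint union of the manifolds given by Lemma \ref{star}. We say that two of the plugs, $(H,f,K)$ and $(H',f',K')$, are {\em paired} by $s\in G$ if
$$H'=sHs^{-1}\qquad\mbox{and}\qquad f'\circ s=-f.$$
Then $s$ induces an isometry from a neighborhood of the wall $S$ to a neighborhood of the wall $S'$. Cut along $S$ and $S'$. Use $s$ to glue the side $f\leq0$ to the side $f'\leq0$, and the side $f\geq0$ to the side $f'\geq0$. A neighborhood of each of the two seams is a copy of a neighborhood of $S$ in $\Hn/H$, so the hyperbolic structure extends across it.

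We carry this out for any collection of disjoint pairs and call it {\em regluing}. The result is a closed hyperbolic manifold, possibly disconnected, with the same total volume. Walls that were not paired are unaffected.

\section{Approximation by short words}
We need to move $P$ by a very small amount using few elements of a fixed finite subset of $G$. The proof is in the spirit of the Solovay--Kitaev argument \cite{DN}.

\begin{lemma}\label{word}
There is a finite set $\cS\subset G$ such that, for all sufficiently small $l$, some product $g$ of at most $C\log(1/l)$ elements of $\cS$ moves $P$ to a disjoint plane $gP$ at distance between $l/2$ and $l$.
\end{lemma}

{\bf Proof:} By Breuillard and Gelander \cite{BG}, a dense subgroup of a connected semisimple Lie group contains a dense free subgroup. So $G$ contains elements $a,b$, as near the identity as we wish, that generate a free group of rank two. Use a left-invariant Riemannian metric on $\mathrm{Isom}(\Hn)$. If $a$ and $b$ are near enough to the identity, the $2^j$ positive words of length $j$ lie in a ball whose $1$-neighborhood has volume at most $C(3/2)^j$. For large $j$ two of them, $u\neq u'$, are then within $e^{-cj}$ of each other, with $c>0$ fixed. Put $h=u^{-1}u'=\exp X$, with $X$ small.

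The entries of $h-1$ lie in $k$. They have a common denominator at most $e^{Cj}$, and their conjugates are at most $e^{Cj}$. Taking the norm of a non-zero entry gives
$$e^{-Cj}\leq|X|\leq Ce^{-cj}.$$

The Lie algebra $\mathfrak{so}(n,1)$ is simple and not compact. So the adjoint orbit of a non-zero vector spans it and is unbounded. By the density of $G$ and compactness of the unit sphere, there is a finite set $\Phi\subset G$ with the following property. For every unit vector $X'$, some $\Ad(\phi)X'$ with $\phi\in\Phi$ has norm at least $2$, and every unit vector is a combination of the $\Ad(\phi)X'$ with coefficients at most $C$. Let $\cS$ consist of $a$, $b$, the elements of $\Phi$, and their inverses.

Fix a small $\theta>0$. Choose $j=O(\log(1/l))$ so that $|X|\leq\theta l$. Conjugating $h$ by a suitable element of $\Phi$ multiplies $|X|$ by a factor between $2$ and $C$. After $O(j)$ such steps we have $\theta l\leq|X|\leq C\theta l$, and $h$ is still a word of length $O(j)$.

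Let $T$ generate the unit speed translation along a geodesic orthogonal to $P$, and put $l_0=3l/4$. Write $l_0T=\sum_\phi c_\phi\Ad(\phi)X$ with $|c_\phi|\leq C/\theta$, and let $n_\phi$ be an integer nearest to $c_\phi$. The element $g=\prod_\phi\phi h^{n_\phi}\phi^{-1}$ is a word of length $O(j)$, and as a matrix
$$g=1+l_0T+O(\theta l+l^2),$$
where the implied constant in this formula does not depend on $\theta$. If $v$ is a unit normal vector of $P$ in Minkowski space, then $\langle Tv,Tv\rangle=-1$. Therefore
$$\langle v,gv\rangle=1-\frac12\langle gv-v,gv-v\rangle=1+\frac{l_0^2}{2}\left(1+O(\theta+l)\right).$$
So $P$ and $gP$ are disjoint, at distance $l_0(1+O(\theta+l))$. For $\theta$ and $l$ small this lies between $l/2$ and $l$.
\eproof

\section{Volume Bounds}
The lower bounds in Theorems \ref{main} and \ref{closed} come from the following result. Explicit constants were obtained by Belolipetsky and Bridgeman \cite{BB}.

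\begin{theorem}{(Bridgeman--Kahn \cite{BK})}\label{identity}
For $n\geq3$ there is a positive decreasing function $F_n$, with $\lim_{l\to0}l^{n-2}F_n(l)>0$, such that the volume of any compact hyperbolic $n$-manifold with non-empty totally geodesic boundary is the sum of $F_n$ over the lengths of its orthogeodesics.
\end{theorem}

In \cite{Ag,BT,BHW} one starts with two rational planes at distance $l$ and passes to a finite cover of a single arithmetic manifold in which their images are disjoint. The planes become complicated as $l\to0$, and that is what makes the cover large. We use instead the planes $P$ and $gP$, which are of bounded complexity for two different lattices, and we move from one lattice to the other in $O(\log(1/l))$ steps. Here again is the statement to be proved.\newline
{\bf Theorem 1.} {\em For each $n\geq 3$ there are constants $c_n,C_n>0$ such that for $0<l\leq\frac12$
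$$c_n\,l^{2-n}\leq V_n(l)\leq C_n\,l^{2-n}\left(\log\frac1l\right)^{n-1}.$$}

{\bf Proof:} Theorem \ref{identity} gives $V_n(l)\geq F_n(l)\geq c_nl^{2-n}$. Since $V_n$ is monotone, it is enough to prove the upper bound for small $l$.

Take $g=s_1\cdots s_m$ from Lemma \ref{word}, with $s_i\in\cS$ and $m\leq C\log(1/l)$. Put
$$\Gamma_i=(s_1\cdots s_i)\Gamma(s_1\cdots s_i)^{-1},\qquad 0\leq i\leq m.$$
As $\cS$ is finite, the index of $\Gamma_{i-1}\cap\Gamma_i$ in $\Gamma_{i-1}$ is at most $C$. Let $\lambda\in[l/2,l]$ be the distance from $P$ to $gP$. Let $\alpha$ be their common perpendicular line, parametrized so that $\Pi(0)=P$ and $\Pi(\lambda)=gP$. Set
$$\epsilon=\frac{\lambda}{4(m+1)},\qquad t_i=4i\epsilon\quad(0\leq i\leq m+1).$$

We choose a plug $(H_i,f_i,K_i)$ for each $(E^-(t_i),E^+(t_i),Z(t_i))$. For $1\leq i\leq m$ we use Lemma \ref{planar}(2), with $H_i<\Gamma_{i-1}\cap\Gamma_i$. For $i=0$ and $i=m+1$ we use Lemma \ref{planar}(3) in $\Gamma_0$ and in $\Gamma_m$, so that $\tilde S_0=P$ and $\tilde S_{m+1}=gP$. Every one of these plugs has size at most $C\epsilon^{2-n}$.

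For $0\leq i\leq m$, the reversed $i$-th plug and the $(i+1)$-st plug form a star in $\Gamma_i$. Indeed its two sets $O_j$ are $\{t<t_i+\epsilon\}$ and $\{t>t_i+3\epsilon\}$. By Lemma \ref{planar}(1), every segment between them meets $D(t_i+2\epsilon)$, and this disk lies in $Z(t_i)\cap Z(t_{i+1})$. Let $I=\alpha([0,\lambda])$ and
$$R_i=\{x\in I\mid f_i(x)\geq0,\ f_{i+1}(x)\leq0\}.$$
The segment $I$ has length less than $1$, lies in every $Z(t_i)$ and meets every $\tilde S_i$. So Lemma \ref{star} applies to $R_i$ with $r=1$. It gives a closed manifold $N_i$ of volume at most $C\epsilon^{2-n}$ in which $S_i$ and $S_{i+1}$ are disjointly embedded.

For $1\leq i\leq m$, the $i$-th plug in $N_{i-1}$ is paired by the identity with its reverse in $N_i$. Let $N$ be the result of regluing along these pairs. It contains $S_0$ and $S_{m+1}$ as disjoint closed embedded totally geodesic hypersurfaces.

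The sets $R_0,\ldots,R_m$ cover $I$. Only consecutive ones meet, and $R_{i-1}\cap R_i=I\cap\tilde S_i$. By Lemma \ref{star}(2), the image of $R_i$ in $N_i$ meets the walls only at the points where $f_i$ or $f_{i+1}$ vanishes. The maps $R_i\to N_i$ therefore combine to a map $I\to N$ that is, near every point, the restriction of an isometric chart. Its image is a geodesic arc of length $\lambda$. The arc is orthogonal to $S_0$ and $S_{m+1}$ at its ends and meets them nowhere else.

Cut $N$ along $S_0\cup S_{m+1}$, and let $M$ be the component containing the arc. Then $M$ is compact, has totally geodesic boundary, and has an orthogeodesic of length $\lambda\leq l$. Finally
$$\Vol(M)\leq\sum_{i=0}^m\Vol(N_i)\leq C(m+1)\left(\frac{m+1}{\lambda}\right)^{n-2}\leq C\,l^{2-n}\left(\log\frac1l\right)^{n-1}.$$
\eproof

{\bf Proof of Theorem \ref{closed}:} Double the manifold constructed above for $l/2$. The orthogeodesic doubles to a closed geodesic of length at most $l$ that crosses $\partial M$.

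Conversely, suppose that a closed geodesic of length at most $l$ crosses a closed embedded totally geodesic hypersurface. Cut along the hypersurface. A piece of the geodesic lifts to an arc joining two distinct boundary planes of the universal cover, so there is an orthogeodesic of length at most $l$. The volume is therefore at least $c_nl^{2-n}$.
\eproof

\section{Free Kleinian groups}
A classical Schottky group has a fundamental domain bounded by disjoint planes, and for such a group one can glue along totally geodesic hypersurfaces as in \cite{Ag,BT}. In general no such planes exist, and we use plugs in their place. We prove Theorem \ref{free} in the following more precise form.\newline
{\bf Theorem 3.} {\em Let $F<G$ be a convex cocompact free group, and let $Z_0\subseteq\Hn$ be a closed convex $F$-invariant set with non-empty interior and compact quotient. Then $Z_0/F$ embeds isometrically in a closed hyperbolic $n$-manifold whose holonomy group contains $F$.}

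{\bf Proof:} We may assume that $F$ is non-trivial. Let $\mathcal T$ be the Cayley tree of a free basis of $F$. Choose a continuous $F$-equivariant map $Z_0\to\mathcal T$, which is necessarily a quasi-isometry. Composing it with the nearest point retraction gives a map $\varphi:\Hn\to\mathcal T$. The retraction extends continuously to the closed ball $\overline{\Hn}$, and the quasi-isometry extends continuously to the limit set. So $\varphi$ extends to a continuous map $\overline{\Hn}\to\mathcal T\cup\partial\mathcal T$. In particular, the preimages of two disjoint closed subtrees have disjoint closures in $\overline{\Hn}$.

Let $s$ be a basis element or the inverse of one. Removing the open middle third of the edge from $1$ to $s$ leaves two closed subtrees. Let $E_s^-$ be the preimage of the one containing $1$, and let $E_s^+$ be the preimage of the other. Then $sE^{\mp}_{s^{-1}}=E_s^\pm$. The sets $O_s=\Hn\setminus E_s^-$ have pairwise disjoint closures in $\overline{\Hn}$, so some compact set $D_0$ meets every segment that joins two of them.

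For each basis element $s$ choose an open ball $Z_s$ containing $D_0$, $sD_0$ and the bounded set $Z_0\setminus(E_s^-\cup E_s^+)$. In the ball model, a half-space that misses a large ball has small Euclidean diameter. Since $E_s^-$ and $E_s^+$ have disjoint closures, $(*)$ holds when $Z_s$ is large enough. Lemma \ref{plug} gives a plug $(H_s,f_s,K_s)$ for $(E_s^-,E_s^+,Z_s)$ with $H_s<\Gamma\cap s\Gamma s^{-1}$. We define the plug for $s^{-1}$ by translating this one by $s^{-1}$ and reversing it. Its group $s^{-1}H_ss$ also lies in $\Gamma$. These plugs form a star, and they are paired by the basis elements.

Let $R$ be the set of $x\in Z_0$ with $f_s(x)\leq0$ for all $s$. It is compact and lies in each $E_s^-\cup Z_s$. Translating the $f_s$ by $F$ attaches a function, up to sign, to every edge of $\mathcal T$. For $x\in Z_0$, the sign of this function at $x$ tells on which side of the edge $\varphi(x)$ lies, except for at most one edge whose open middle third contains $\varphi(x)$. Hence $x$ lies in exactly one translate of $R$, unless the exceptional function vanishes at $x$, in which case it lies in two adjacent translates. Thus $Z_0/F$ is obtained from $R$ by identifying $R\cap\tilde S_{s^{-1}}$ with $R\cap\tilde S_s$ by means of $s$.

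Apply Lemma \ref{star} to this star and to $R$, and reglue along all the pairs. The set $R$ embeds in the manifold cut along the walls, and regluing makes exactly the identifications just described. So $Z_0/F$ embeds, by a local isometry, in a component of the reglued manifold. As $Z_0$ is convex, this map lifts to an isometric embedding of $Z_0$ in the universal cover. We normalize the lift to be the inclusion, and then the holonomy group contains $F$.
\eproof

The second part of Theorem \ref{free} now follows. Convex cocompact representations of a free group form an open set, on which the quotient manifold varies continuously in the geometric topology. Since $G$ is dense, an arbitrarily small change of the generators puts the group in $G$. We then take $Z_0$ to contain an arbitrarily large ball about the base point.

\section{Examples and remarks}

{\bf Long orthogeodesics}\newline
Apply Lemma \ref{cover} to $H=\Delta$ and $Z=N_{l/2}(P)$, and cut along $P/\Delta$. This gives a manifold of volume at most $Ce^{(n-1)l/2}$ whose orthogeodesics all have length at least $l$. Conversely such a manifold contains a collar of width $l/2$ about its boundary, and the area of the boundary is bounded below in terms of $n$. So for $l\geq1$ the least volume is comparable to $e^{(n-1)l/2}$. The area bound of \cite{BK} combines the collar estimate with the short orthogeodesic estimate. Both are therefore of the right order, the second up to the logarithm in Theorem \ref{main}.

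{\bf Margulis numbers}\newline
Belolipetsky \cite[\S5]{Be} describes examples, due to Kapovich, of convex cocompact free groups of rank two in $\mathrm{Isom}(\Hn)$ whose generators move a point by at most $A/\sqrt n$, with $A$ absolute. He asks whether lattices can also have such small Margulis numbers. Applying Theorem \ref{free} to those groups gives closed hyperbolic $n$-manifolds with Margulis number at most $2A/\sqrt n$.

{\bf What is not proved}\newline
We do not know whether the logarithmic factor in Theorem \ref{main} is needed. For arbitrary closed manifolds of dimension $n\geq4$, the known lower bound for the volume in terms of the systole \cite{Re} has an exponent smaller than $1$. Theorem \ref{closed} is thus known to be optimal only in the class stated there. Finally, Theorem \ref{free} treats only free groups, whereas in dimension three Brooks' theorem covers all convex cocompact groups.

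\end{document}
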